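\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tD}{\tilde D}
\newcommand{\tE}{\tilde E}
\newcommand{\tP}{\tilde\Phi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Euler flows within a logarithm of the Onsager exponent]{Compactly supported Euler flows within a logarithm of the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
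We construct nonzero weak solutions of the incompressible Euler equations in $\R^n$, $n\ge3$, which have compact support in space and time and whose velocity has modulus of continuity $h^{1/3}(\log\frac1h)^A$. Their kinetic energy is continuously differentiable and their local energy defect is bounded. The best modulus previously known for a non-conservative solution, obtained by P.~Isett on the torus, exceeds $h^{1/3}$ by a factor which grows faster than every power of the logarithm. Our convex integration scheme passes the energy flux from one scale to the next with a constant that tends to $1$. In the plane it gives compactly supported solutions of every H\"older exponent below $1/3$.
\end{abstract}

\maketitle

\section{Introduction}

The velocity $v$ and the pressure $p$ of an ideal incompressible fluid filling $\R^n$, $n\ge 2$, obey the Euler equations
\begin{equation}\label{euler}
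\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0 .
\end{equation}
By a \emph{weak solution} we mean a bounded pair $(v,p)$ satisfying \eqref{euler} in the sense of distributions. A smooth solution with compact support in space and time is zero, because it conserves the energy $e(t)=\frac12\int|v|^2\,dx$. Scheffer \cite{Sch} and Shnirelman \cite{Shn1} discovered that this fails for square integrable solutions in the plane. De Lellis and Sz\'ekelyhidi \cite[Theorem 1.1]{DS09} proved that in every dimension there are nonzero compactly supported solutions with bounded velocity and pressure.

It is natural to ask how regular such a solution can be. As predicted by Onsager \cite{Ons}, the energy is conserved if $v$ has a H\"older exponent larger than $1/3$ \cite{Ey,CET}, and even a modulus of continuity $o(h^{1/3})$ suffices \cite{CCFS}. On the torus, a line of work starting from \cite{DS13} (see \cite{BDIS,DaS}) led to non-conservative solutions of every exponent below $1/3$. They are due to Isett \cite{Is18} for $n=3$ and to Giri and Radu \cite{GR} for $n=2$; dissipative versions are in \cite{BDSV,DLY}. With compact support in $\R^3\times\R$, Isett and Oh \cite{IO} reached the exponents below $1/5$, and Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} those below $1/3$. To our knowledge, the closest approach to the endpoint is that of Isett \cite{Is24}, whose periodic solutions have the modulus of continuity
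\begin{equation}\label{isett}
h^{1/3}\exp\Big(B\sqrt{\log\tfrac1h\,\log\log\tfrac1h}\,\Big).
\end{equation}
We replace the exponential factor by a power of the logarithm, and we do so with compact support.

\begin{theorem}\label{t:main}
Let $n\ge3$ and let $\Omega\subset\R^n\times\R$ be open and nonempty. There is a weak solution $(v,p)$ of \eqref{euler} with compact support in $\Omega$ and $v\not\equiv0$ such that
\begin{equation}\label{modulus}
\begin{split}
|v(X)-v(X')|&\le C_*h^{1/3}\big(\log\tfrac1h\big)^A,\\
|p(X)-p(X')|&\le C_*h^{2/3}\big(\log\tfrac1h\big)^A
\end{split}
\end{equation}
whenever $X,X'\in\R^n\times\R$ and $0<h=|X-X'|\le\frac12$. The exponent $A$ depends only on $n$, while $C_*$ depends on the solution.
\end{theorem}

Solutions with decreasing energy go back to \cite{Shn2}. Isett \cite{Is24} showed that a solution of class $C_tC^{1/3}_x$ has a $C^1$ energy and a bounded energy defect in the sense of Duchon and Robert \cite{DR}. Our solutions have both of these endpoint properties.

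\begin{theorem}\label{t:energy}
The solution of Theorem \ref{t:main} can be chosen so that
\begin{itemize}
\item $\partial_t\frac{|v|^2}2+\dv\big((\frac{|v|^2}2+p)v\big)$ belongs to $L^\infty(\R^n\times\R)$;
\item $e\in C^1(\R)$, and hence $e$ is strictly decreasing on some interval.
\end{itemize}
\end{theorem}

The mechanism behind these results needs three dimensions. The remaining part of the construction does not, and it yields the following theorem.

\begin{theorem}\label{t:plane}
Let $n=2$, $0<\beta<1/3$, and let $\Omega\subset\R^2\times\R$ be open and nonempty. There is a weak solution with compact support in $\Omega$ such that $v\not\equiv0$, $v\in C^\beta(\R^2\times\R)$ and $p\in C^{2\beta}(\R^2\times\R)$.
\end{theorem}

The proof has two main features. The first concerns constants. In the known schemes, each step multiplies the bound on the energy flux (the product of the Reynolds stress and the velocity gradient) by a factor larger than $1$. The loss in \eqref{isett} comes from balancing these factors against the ratio of consecutive frequencies. It was observed in \cite{IO,Is24} that a step whose factor is, or tends to, $1$ would be needed to do much better. Our step has the factor $1+C/H$ and a frequency ratio polynomial in $H$, so we can take $H\approx q^2$ at step $q$. It uses plane waves which the underlying shear does not distort. They exchange energy with the shear through the lift-up effect of hydrodynamic stability theory \cite{EP}, and their profile spreads the flux almost evenly.

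Secondly, the construction is local. We keep different waves apart by confining them to thin travelling slabs. This requires a small velocity corrector, in the spirit of the temporal correctors of \cite{BV,CL} and, most closely, of the Newton step of \cite{GR}. Since our corrector oscillates in space as well as in time, it can be computed to high order from potentials like those of \cite{DS09}, and no Leray projection is needed. We borrow transported phases and material derivative estimates from \cite{BDIS,Is18}, the rank-one decomposition from Nash \cite{Na}, and the absorption of an error into the stress being corrected from K\"all\'en \cite{Ka}.

We do not reach the endpoint $C^{1/3}$, which remains open (see \cite{Dr} for a recent discussion). It would require bounded $H$, and then the factors $1+C/H$ would no longer have a finite product. Nor do we obtain \eqref{modulus} for $n=2$, or a sign for the energy defect.

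Section \ref{s:shear} describes the mechanism and states the iteration step, Proposition \ref{p:step}. Section \ref{s:slabs} shows how to separate the waves. In Section \ref{s:main} we prove Proposition \ref{p:step} and deduce Theorems \ref{t:main} and \ref{t:energy}. Section \ref{s:plane} contains the proof of Theorem \ref{t:plane}.

\section{Plane waves on a shear flow}\label{s:shear}

A \emph{subsolution} is a triple $(v,p,R)\in C_c^\infty(\R^n\times\R)$, with $R$ symmetric, such that
\[
\partial_tv+\dv(v\otimes v+R)+\nabla p=0,\qquad\dv v=0 .
\]
We write $D=\partial_t+v\cdot\nabla$ and $(\nabla v)_{ij}=\partial_jv_i$. Every subsolution satisfies
\begin{equation}\label{balance}
\partial_t\tfrac{|v|^2}2+\dv\big((\tfrac{|v|^2}2+p)v+Rv\big)=R:\nabla v .
\end{equation}
We write $X\equiv\tilde X$ if $X-\tilde X$ is the sum of a divergence--free symmetric field and a field $\pi\Id$. The latter is absorbed by the pressure. We say that a divergence--free field $w$ \emph{turns} $X$ into $\tilde X$ if, whenever $v$ is the velocity of a subsolution with stress $R_0+X$, the field $v+w$ is the velocity of one with stress $R_0+\tilde X$. If
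\begin{equation}\label{lin}
\partial_tw+\dv(v\otimes w+w\otimes v)=\dv Z
\end{equation}
with $Z$ symmetric, then $w$ turns $X$ into $X-Z-w\otimes w$.

The following computation motivates our definitions. Take the shear $v=sx_ne_1$ and the stress $\alpha^2a\otimes a$, with $|a|=1$. If $n\ge3$, there is a unit vector $k$ orthogonal to both $a$ and $e_1$. Let $U=V'$ be periodic, with $U^2$ of mean $1$. The wave $w=\alpha U(Nk\cdot x)a$ cancels the stress on average, and its phase is transported by $v$. It is subject only to the force $w\cdot\nabla v=\alpha s(a\cdot e_n)Ue_1$. This force is balanced by a stress of size $\sigma=-N^{-1}\alpha s(a\cdot e_n)V$, and the new shear is $s'=N\alpha U'$. Hence
\[
|\sigma s'|=\alpha^2|s|\,|a\cdot e_n|\;|U'V| .
\]
The mean of $U'V$ is $-1$, and $U$ can be chosen with $\sup|U'V|$ close to $1$. The product of stress and shear is then almost preserved. We shall propagate this product with a sharp constant and allow polynomial losses in everything else.

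\subsection{Function classes}
Given $v$, we write $f\in\G(A;\lambda,\mu)$ if
\[
|X_1\cdots X_jf|\le A\,(j!)^2\quad\text{for all $j\ge0$, }\ X_i\in\{\lambda^{-1}\partial_1,\dots,\lambda^{-1}\partial_n,\mu^{-1}D\}.
\]
We call $A$ the amplitude and $\lambda,\mu$ the frequencies. Working with these Gevrey classes makes mollification unnecessary. A \emph{symbol} is a function $f(x,t,\theta)$ with $\theta\in\R/\mathbb Z$. For symbols, the class $\G(A;\lambda,\mu,\Lambda)$ is defined by adding $\Lambda^{-1}\partial_\theta$ to the list, with $\Lambda\ge1$. The $\theta$-mean is $\langle f\rangle$, and $\partial_\theta^{-1}f$ is the zero-mean primitive of a zero-mean symbol. Given a phase $\psi(x,t)$, we put $f(\psi)=f(x,t,\psi(x,t))$. Derivatives of $f(\psi)$ correspond to the operators
\[
\partial_j^\psi=\partial_j+(\partial_j\psi)\partial_\theta,\qquad D^\psi=D+(D\psi)\partial_\theta .
\]

\begin{lemma}\label{l:rules}
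\begin{itemize}
\item[(a)] Products multiply amplitudes, up to a constant. Applying one $X_i$ multiplies the frequencies by $4$. The operators $\langle\cdot\rangle$ and $\partial_\theta^{-1}$ preserve the classes.
\item[(b)] If $f$ has amplitude $A$ and $\Gamma$ is of Gevrey class $2$ on the range of $f$, then $\Gamma(f)$ has amplitude $C_\Gamma$, with frequencies multiplied by $C_\Gamma(1+A)$.
\item[(c)] If $f$ has amplitude $A$ and $|f|\le A'\le A$, then $f$ has amplitude $A'$, with frequencies multiplied by $A/A'$.
\item[(d)] Let $Y_a=\sum_bc_{ab}X_b$, where the $c_{ab}$ have amplitude $1$ with respect to the fields $X_b$. If $f$ has amplitude $A$ with respect to the $X_b$, then it has amplitude $A$ with respect to the fields $Y_a/C$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\sum_i\binom ji^{-1}\le3$ and $(j+1)^2\le4^j$, and (c) is immediate. For (b) and (d), expand a derivative of order $j$ by the chain and Leibniz rules, which do not require the fields to commute. In each term the orders $j_i$ of the derivatives of $f$ and $c_{ab}$ add up to $j$. In (d) we use $\prod j_i!\le j!$. In (b) we use $l!\prod j_i!\le j!$, where $l$ is the number of factors. This extracts one factor $j!$ and leaves the sums which occur for analytic functions. By the majorant $1/(1-y)$, these are at most $C^jj!$ in (d) and $C_\Gamma^{j+1}(1+A)^jj!$ in (b).
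\end{proof}

We use four parameters: a large integer $H$, and
\[
K=H^\kappa,\qquad L=K^\ell,\qquad M=L^m .
\]
The letter $C$ denotes constants which depend only on $n$. The integers $\kappa,\ell,m$ are taken so large that
\[
H^C\le K^{1/4},\qquad K^C\le L^{1/4},\qquad L^C\le M^{1/100}
\]
for the finitely many such constants that occur. Then $H\ge H_0(n,\kappa,\ell,m)$ is taken so large that every constant depending on $\kappa,\ell,m$ is at most $H$. In particular, if an operation multiplies the frequencies by $C$ and is repeated a number of times depending on $m$, the total factor is at most $H$.

For functions and symbols we write
\[
f=O_\mu(A)\quad\text{if}\quad f\in\G(L^CA;L^C,K^C\mu,K^C),
\]
and $f=O(A)$ if this holds with some $\mu\le L^C$. \emph{The symbol $O$ always has this meaning}, so it is preserved by differentiation. By Lemma \ref{l:rules}(d), the class $O(A)$ does not change if an $O(1)$ field is added to $v$.

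A \emph{cutoff} is a smooth compactly supported function with values in $[0,1]$. Fix a nondecreasing function $\vartheta$ of Gevrey class $2$ which is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. For a cutoff $\zeta$ and $i\ge0$, put $\zeta^{[i]}=\vartheta(2^i\zeta)$. This function is $1$ on $\{\zeta\ge2^{-i}\}$ and $0$ on $\{\zeta\le2^{-i-1}\}$.

\subsection{The iteration step}
Let $d_0=1/(100n)$ and let $\mathrm O_n$ be the orthogonal group. A \emph{cell} is a pair $(\zeta,\Phi)$, where $\zeta$ is a cutoff and $\Phi(x,t)\in\R^n$ is a smooth map, defined near $\supp\zeta$, with $\dist(\nabla\Phi,\mathrm O_n)\le d_0$. We write $E=(\nabla\Phi)^{-1}$. We also refer to the set $\supp\zeta$ as the cell, and estimates for objects attached to a cell are meant on this set. Families of cells are always finite and pairwise disjoint.

\begin{definition}\label{d:adm}
Write $\G(A)=\G(A;L,M^{-0.9})$. A subsolution is \emph{$(H,F,d)$-admissible with cutoff $\chi$} if
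\[
R=r+\sum_{\text{cells}}\Big(Y+\sum_\pm\gamma_\pm^2\,Ea_\pm\otimes Ea_\pm\Big)
\]
for a family of cells, with constant unit vectors $a_\pm$ and a function $s$ attached to each cell, and the following conditions hold.
\begin{itemize}
\item[(A1)] $\chi=1$ on $\supp r$ and on the cells. Moreover $\chi,\nabla v,Dv\in\G(L)$ and $r\in\G(M^{-1.3})$.
\item[(A2)] In each cell, $\dist(\nabla\Phi,\mathrm O_n)\le d$ and $\supp Y\subset\{\zeta=1\}$. There are cutoffs $\zeta_\pm$, with disjoint supports in $\{\zeta=1\}$, such that $\zeta_\pm=1$ on $\supp\gamma_\pm$. Moreover
\begin{gather*}
\zeta,\ \zeta_\pm,\ \nabla\Phi,\ s\in\G(L),\qquad\gamma_\pm\in\G(LM^{-1/2}),\qquad Y\in\G(L/M),\\
D\Phi_n,\quad D^2\Phi,\quad\nabla D\Phi-s\,e_1\otimes\nabla\Phi_n\ \in\G(M^{-0.9}).
\end{gather*}
\item[(A3)] In each cell, $|s|\le K$, $\gamma_\pm^2\le K/M$, $|Y|\le K/M$, and
\[
\gamma_\pm^2\,|s|\,|a_\pm\cdot e_n|\le\frac FM,\qquad|Y|\,|s|\le\frac1{H^2M}.
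\]
\end{itemize}
\end{definition}

Since
\begin{equation}\label{gradv}
\nabla v=E(\nabla D\Phi-D\nabla\Phi),
\end{equation}
in each cell we have $\nabla v=s\,Ee_1\otimes\nabla\Phi_n+O(M^{-0.9})$. Thus $v$ is almost a shear there. Let
\[
\Pi=\sum_\pm\gamma_\pm^2\,s\,(a_\pm\cdot e_n)\,Ee_1\cdot Ea_\pm
\]
in the cells, and $\Pi=0$ elsewhere. By (A1)--(A3),
\begin{equation}\label{flux}
|R:\nabla v-\Pi|\le\frac C{H^2M},\qquad|\Pi|\le\frac{CF}M .
\end{equation}

To \emph{rescale by $(\lambda,S)$} means to replace $(v,p,R)$ by the subsolution $(v/c,p/c^2,R/c^2)(x/\lambda,t/S)$, where $c=S/\lambda$. The objects $\Phi,s,\gamma_\pm$ are then multiplied by $\lambda,1/S,1/c$ respectively. The core of the paper is the following statement.

\begin{proposition}\label{p:step}
Let $n\ge3$, $1\le F\le2$, $d+1/H\le d_0$, and let $H'\in[H,2H]$ be an integer. Let $M'$ be the value of $M$ which corresponds to $H'$, and put $N=M^2/\sqrt{M'}$. If $(v,p,R)$ is $(H,F,d)$-admissible with cutoff $\chi$, then there is a subsolution $(v',p',R')$, with material derivative $D'$, which has the following properties.
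\begin{itemize}
\item[(i)] After rescaling by $(N,M)$ it is $(H',F+C/H,d+1/H)$-admissible, and its cutoff is the rescaling of $\chi^{[1]}$.
\item[(ii)] $y=v'-v$ and $\pi=p'-p$ are supported in $\supp\chi$, and $y=\dv\Psi$, where
\[
|\Psi|,|y|,|\pi|\le1,\qquad|\nabla y|,|D'y|,|\nabla\pi|,|D'\pi|\le M^2 .
\]
\item[(iii)] If the time slices of $\supp\chi$ have volume at most $\mathcal V$, then
\[
\Big|\int(R':\nabla v'-R:\nabla v)\,dx\Big|\le\frac{C\mathcal V}{HM}\quad\text{for all }t.
\]
\end{itemize}
\end{proposition}

\section{Separation of the waves}\label{s:slabs}

Before adding waves, we turn the stress into a sum of rank-one fields with disjoint supports. Let $a_1,\dots,a_{n_*}$ be the vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$. A symmetric matrix $X$ is the combination of the matrices $a_l\otimes a_l$ with respective coefficients $X_{ii}-\frac{n-1}{2n}$ and $\frac1{2n}\pm X_{ij}$. Hence $X=\sum\Gamma_l(X)^2a_l\otimes a_l$ for $|X-\Id|\le5d_0$, with $\Gamma_l$ analytic and positive. Suppose that in a cell we have $\supp Y\subset\{\zeta=1\}$ and $|Y|\le d_0\varrho$, where $\varrho>0$. Then the functions
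\begin{equation}\label{decomp}
\gamma_i=\zeta^{[0]}\varrho^{1/2}\,\Gamma_i\big(\nabla\Phi\,(\Id+Y/\varrho)\,\nabla\Phi^T\big),\qquad\zeta_i=\zeta^{[1]}
\end{equation}
satisfy $\sum_{i=1}^{n_*}\gamma_i^2Ea_i\otimes Ea_i=Y+(\zeta^{[0]})^2\varrho\,\Id\equiv Y$.

\begin{proposition}\label{p:sep}
Let $L^{-3}\le\mu\le L^C$ and $M^{-2}\le\eta\le\delta\le M^{-0.9}$. Let $\nabla v=O_\mu(1)$, and consider a family of cells, each with the following data.
\begin{itemize}
\item A function $s=O_\mu(1)$, with $s=0$ if $n=2$, such that $D\Phi_n$, $D^2\Phi$ and $\nabla D\Phi-s\,e_1\otimes\nabla\Phi_n$ are $O_\mu(\delta)$.
\item For $i\in\{+,-,1,\dots,n_*\}$, a constant unit vector $a_i$, a function $\gamma_i=O_\mu(\eta^{1/2})$, and a cutoff $\zeta_i$ which is $1$ on $\supp\gamma_i$ and is supported in $\{\zeta\ge\frac14\}$. The supports of $\zeta_+$ and $\zeta_-$ are disjoint.
\end{itemize}
Let $r=O_\mu(\eta)$ be symmetric, and let $\chi$ be a cutoff which is $1$ on $\supp r$ and on the cells. Assume that $\nabla\Phi$ and all the cutoffs lie in $\G(2;L^C,\mu)$.

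Then there are a divergence--free field $z=\dv\Psi$, with $\Psi=O(\eta)$ supported in the cells, and a family of new cells $(\tilde\zeta,\tP)$, each with a function $\alpha$, such that $z$ turns
\[
r+\sum_{\text{cells}}\sum_i\gamma_i^2Ea_i\otimes Ea_i\quad\text{into}\quad\varpi r+r_*+\sum_{\text{new cells}}\alpha^2\tE e_1\otimes\tE e_1+O(\eta^2\delta).
\]
The pressure changes by $O(\eta)$, and only in the cells. With $\tD=D+z\cdot\nabla$, the following hold.
\begin{itemize}
\item[(a)] $\varpi=O(1)$ is scalar and $r_*=O(\eta\delta)$. There is a cutoff $\tilde\chi\le\chi$, with $\tilde\chi=O(1)$, which is $1$ on the supports of $\varpi r$ and $r_*$ and vanishes on the new cells.
\item[(b)] Each new cell lies in an old one and belongs to an index $i$. The cutoff $\tilde\zeta=O(1)$ is $1$ on $\supp\alpha$, and $\alpha=O(\eta^{1/2})$. There is $Q\in\mathrm O_n$, with $Qa_i=e_1$, and with $Qe_1\perp e_n$ if $n\ge3$, such that
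\begin{gather*}
\nabla\tP=Q\nabla\Phi+O(\delta),\qquad\tD\tP_n=O(\eta\delta),\\
\tD^2\tP=O(\delta),\qquad\nabla\tD\tP=O(1).
\end{gather*}
\item[(c)] $\alpha^2\le(1+C/H)\gamma_i^2$ if $i=\pm$, and $\alpha^2\le CH\gamma_i^2$ otherwise. Moreover
\[
|\tD\alpha|\le K\big(L^2\mu|\gamma_i|+|D\gamma_i|\big)+L^C\eta^{3/2}.
\]
\item[(d)] Fix an old cell and an index $i$, and sum over the corresponding new cells. At each time, the mean of $(\sum\alpha^2-\gamma_i^2)\,s\,Ee_1\cdot Ea_i$ over the slice of the old cell is at most $M^{-3}$ in modulus.
\end{itemize}
\end{proposition}

It is understood that $\dist(\nabla\Phi,\mathrm O_n)\le d_0-1/H$, so that the new pairs are again cells. The proof rests on two lemmas, which we prove at the end of the section. The first provides localized plane waves. For a vector $k\ne0$, let $\hat k=k/|k|^2$, let $f^\perp$ be the projection of $f$ onto $k^\perp$, and put
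\[
\T(f)=\hat k\otimes f^\perp+f^\perp\otimes\hat k .
\]

\begin{lemma}\label{l:pot}
Let $\nabla\psi=\nu k$, where $k\in\G(2;\lambda,\mu)$, $|k|\ge\frac12$ and $\nu\ge\lambda$. Let $\nabla v,D\psi\in\G(S;\lambda,\mu)$ with $S\ge\mu$, and let $\Lambda\le K^C$. Write $[A]$ for the zero-mean symbols in $\G(K^CA;C\lambda,C\mu,C\Lambda)$.
\begin{itemize}
\item[(i)] If $X\in\G(A;\lambda,\mu,\Lambda)$ is symmetric with zero mean, then
\[
X(\psi)\equiv(\T(Xk)+X')(\psi),\qquad X'\in[A\lambda/\nu].
\]
\item[(ii)] If $b\in\G(A;\lambda,\mu,\Lambda)$ has zero mean and $b\cdot k=0$, then there is a divergence--free field $w=(b+b')(\psi)=\dv(\Psi(\psi))$, with $b'\in[A\lambda/\nu]$ and $\Psi\in[A/\nu]$, such that \eqref{lin} holds with
\[
Z\equiv\Big(\nu^{-1}\T\big(\partial_\theta^{-1}(D^\psi b+\nabla v\,b)\big)+Z'\Big)(\psi),\qquad Z'\in[AS\lambda/\nu^2].
\]
\end{itemize}
The pressures involved lie in $[A]$ and $[AS/\nu]$ respectively. Everything vanishes for $(x,t)$ outside the support of $X$ or $b$.
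\end{lemma}

The second provides transported phases.

\begin{lemma}\label{l:taylor}
Let $\nabla Df^0,D^2f^0\in\G(A;\lambda,\mu)$, and let $T\le L^2$ satisfy $T\mu\le L^{-1/2}$. Then for $|t-t_0|\le T$ there is a function $f$ such that
\[
\nabla f-\nabla f^0\in\G\big(HAT(1+\lambda T);H\lambda,H/T\big),\quad Df\in\G(AM^{-7};H\lambda,H/T).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:sep}]
It suffices to treat one cell. Let $\lambda\le L^C$ be a spatial frequency valid for all the data, and put
\[
T=\frac1{L\mu},\qquad\omega=L^2\mu,\qquad\psi=\nu\Phi_n-\omega t,\qquad k=\nabla\Phi_n .
\]
Here $\nu=L\lambda S/\omega$, where $S\in[\omega,L^C]$ is an amplitude valid for $\nabla v$. Then $\nu\le L^C$ and $D\psi=-\omega+O_\mu(\delta)$. All symbols in this proof have spatial frequency at most $K^C\lambda$. By Lemma \ref{l:rules}(d), evaluating an $O(A)$ symbol at $\theta=\psi$ gives an $O(A)$ function.

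\medskip\noindent\textbf{Step 1. The slabs.}
Choose intervals $I_0,I_1,\dots,I_{n_*},I_*\subset(0,1)$ at distance at least $1/H$ from each other and from $0$ and $1$. We take $|I_0|\ge1-C/H$ and give the others length $1/H$. Choose $g_i\ge0$, supported in $I_i$, with
\[
\int g_i^2=1,\qquad g_0^2\le1+C/H,\qquad g_i^2\le CH,
\]
and put $g_\pm=g_0$. For $0\le j<H$ and $\theta\in[0,1)$, let $g_{ij}(\theta)=g_i(H\theta-j)$. Thus $\langle g_{ij}^2\rangle=1/H$. Let $g_*\ge0$ be a function of $\theta$, with mean $1$, supported where $H\theta\in I_*+\mathbb Z$. There are cutoffs $\tilde g_{ij},\tilde g_*$, equal to $1$ on the supports of $g_{ij},g_*$, whose supports are disjoint except that $\tilde g_{+j}=\tilde g_{-j}$.

Next, let $\phi$ be a cutoff supported in $[\frac1{4H},1-\frac1{4H}]$ and equal to $1$ on $[\frac1{2H},1-\frac1{2H}]$. The squares of the functions $\phi(t/T-l-j/H)$, for $0\le j<H$ and $l\in\mathbb Z$, add up to a number in $[H-1,H]$. Normalizing them, we get functions $\phi_{jl}(t)$ with
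\[
\sum_{j,l}\phi_{jl}^2=H,\qquad\phi_{jl}^2\le1+2/H .
\]
Let $\tilde\phi_{jl}$ be a cutoff equal to $1$ on $\supp\phi_{jl}$ and supported in the window $\{0<t/T-l-j/H<1\}$. All these functions can be chosen with amplitude and frequency $H^C$ in the variables $\theta$ and $t/T$.

The new cells are indexed by $(i,j,l)$, with
\[
\alpha=\gamma_i\,g_{ij}(\psi)\,\phi_{jl},\qquad\tilde\zeta=\zeta_i\,\tilde g_{ij}(\psi)\,\tilde\phi_{jl}.
\]
They are pairwise disjoint. Regarding $\alpha$ as a symbol, we have $\sum_{j,l}\langle\alpha^2\rangle=\gamma_i^2$. Therefore the symbol
\[
P_1=\sum_{i,j,l}\alpha^2Ea_i\otimes Ea_i-\sum_i\gamma_i^2Ea_i\otimes Ea_i+\zeta^{[3]}(g_*-1)\,r=O_{L\mu}(\eta)
\]
has zero mean.

\medskip\noindent\textbf{Step 2. The linearized problem.}
Let $P=O_{L\mu}(A)$, with $A\le1$, be a symmetric zero-mean symbol supported in the cell. We claim that there is a zero-mean symbol $z[P]=O_{L\mu}(A)$ such that $w=z[P](\psi)$ is divergence--free and satisfies \eqref{lin} with $Z\equiv-P(\psi)+O(M^{-6})$.

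Let $A_0$ be the amplitude of $P$, and apply Lemma \ref{l:pot} to $X=P$ and $b=\frac\nu\omega(Pk)^\perp$. Since $b\cdot k=0$, \eqref{gradv} gives
\[
\nabla v\,b=E\big(\nabla D\Phi-s\,e_1\otimes k-D\nabla\Phi\big)b ,
\]
and the matrix on the right has amplitude $C\mu$. Also $D^\psi b=-\omega\partial_\theta b+Db+\nu(D\Phi_n)\partial_\theta b$. The term $-\omega\partial_\theta b$ contributes $-\T(Pk)$ to $Z$. Hence $Z+P(\psi)\equiv P'(\psi)$, where $P'$ has zero mean and amplitude at most
\[
K^C\Big(\frac{L\mu}\omega+\frac{L^C\delta}\omega+\frac{S\lambda}{\omega\nu}\Big)A_0\le L^{-1/2}A_0 .
\]
The frequencies have grown only by a constant factor. We repeat the procedure with $P'$ in place of $P$. Adding up $12m$ such perturbations proves the claim. Their sum is the divergence of an $O(A)$ field, and the pressure is $O(A)$.

Put $z_1=z[P_1]=O_{L\mu}(\eta)$.

\medskip\noindent\textbf{Step 3. The new charts.}
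Fix $(i,j,l)$. Choose $Q\in\mathrm O_n$ with rows $Q_1=a_i,Q_2,\dots,Q_n$, such that $Q_n\perp e_1$ if $n\ge3$. Then $f^0=Q_n\cdot\Phi$ satisfies $\nabla Df^0,D^2f^0=O_\mu(\delta)$, because the term containing $s$ drops out. On the window of $\phi_{jl}$, Lemma \ref{l:taylor} gives $f$ with
\[
\nabla f=\nabla f^0+O_{L\mu}(\delta),\qquad Df=O(M^{-6}).
\]
On zero-mean symbols, $-\omega^{-1}\partial_\theta^{-1}$ inverts $D^\psi$ up to a relative error $K^C/L$. Iterating as in Step 2, we find a zero-mean symbol $f_1=O_{L\mu}(\eta)$ with $D^\psi f_1=-z_1\cdot\nabla f+O(M^{-6})$. Put
\[
\tP=\big(Q_1\cdot\Phi,\ \dots,\ Q_{n-1}\cdot\Phi,\ f+f_1(\psi)\big).
\]
Then $\nabla\tP$ is the evaluation of a symbol of the form $Q\nabla\Phi+O_{L\mu}(\delta)$. As symbols, therefore, $\tE e_1=Ea_i+O_{L\mu}(\delta)$.

\medskip\noindent\textbf{Step 4. The quadratic errors.}
The symbol
\[
W=z_1\otimes z_1+\sum_{i,j,l}\alpha^2\big(\tE e_1\otimes\tE e_1-Ea_i\otimes Ea_i\big)
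\]
is $O_{L\mu}(\eta\delta)$. Put
\[
P_2=W-\langle W\rangle g_*,\qquad z_2=z[P_2]=O(\eta\delta),\qquad z=(z_1+z_2)(\psi).
\]
By \eqref{lin} and Step 2, $z$ adds $(P_1+P_2-z_1\otimes z_1)(\psi)+O(\eta^2\delta)$ to the stress. This is the assertion of the proposition, with
\[
\varpi=1+\zeta^{[3]}(g_*(\psi)-1),\qquad r_*=-\langle W\rangle g_*(\psi).
\]
Property (a) holds with $\tilde\chi=\chi\big(1-\zeta^{[2]}(1-\tilde g_*(\psi))\big)$. For (b), note that
\[
\tD\tP_n=Df+(D^\psi f_1+z_1\cdot\nabla f)+z_2\cdot\nabla f+z\cdot\nabla^\psi f_1=O(\eta\delta).
\]
The bounds for the other components of $\tP$ follow from $\tD\Phi=D\Phi+O(\eta)$ and $\nabla D\Phi=O(1)$. Property (c) follows from the formula for $\alpha$, since $|D\psi|\le2\omega$. Finally, the function in (d) is $X(\psi)$ for a zero-mean symbol $X=O(\eta)$, and
\begin{equation}\label{ibp}
\int X(\psi)\,dx=-\nu^{-1}\int\big(\dv_x(\hat k\,\partial_\theta^{-1}X)\big)(\psi)\,dx .
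\end{equation}
Each use of this identity gains a factor $K^C\lambda/\nu\le L^{-1/2}$, and $6m$ uses give (d).
\end{proof}

The proposition treats stress which lies in cells. An arbitrary stress can be treated by applying it twice.

\begin{corollary}\label{c:generic}
Let $M^{-2}\le\eta\le M^{-0.9}$ and $\nabla v,Dv=O(1)$. Let $r=O(\eta)$ be symmetric, and let $\chi=O(1)$ be a cutoff equal to $1$ on $\supp r$. Then there is a divergence--free field $z=\dv\Psi$, with $\Psi=O(\eta)$, which turns $r$ into
\[
\sum_{\text{new cells}}\alpha^2\tE e_1\otimes\tE e_1+O(\eta^2)
\]
and changes the pressure by $O(\eta)$. Everything is supported in $\{\chi>0\}$. In each new cell, $\tilde\zeta=1$ on $\supp\alpha$, $\dist(\nabla\tP,\mathrm O_n)\le1/H$, and
\[
\tilde\zeta,\nabla\tP,\nabla\tD\tP=O(1),\quad\alpha=O(\eta^{1/2}),\quad\tD\tP_n=O(\eta^2),\quad\tD^2\tP=O(\eta).
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{l:taylor} to $f^0=x$, with $T=\tau=L^{-C}$ and $t_0=j\tau$, $j\in\mathbb Z$. If $C$ is large enough, we get maps $\Phi^j$ on $\{|t-j\tau|\le\tau\}$ with $\nabla\Phi^j=O(1)$, $|\nabla\Phi^j-\Id|\le1/L$ and $D\Phi^j=O(M^{-6})$. Let $\varphi_j(t)=O(1)$ be a partition of unity with $\varphi_j$ supported in $\{|t-j\tau|\le\frac23\tau\}$. Let $\tilde\varphi_j=O(1)$ be a cutoff equal to $1$ on this set and supported in $\{|t-j\tau|\le\frac34\tau\}$.

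For even $j$, consider the cells $(\chi^{[0]}\tilde\varphi_j,\Phi^j)$ with $s=\gamma_\pm=0$. Decompose $Y=\varphi_jr$ by \eqref{decomp}, with a constant $\varrho=L^C\eta$. Apply Proposition \ref{p:sep} with $\delta=\eta$, the cutoff $\chi^{[1]}$, and $\sum_{j\text{ odd}}\varphi_jr$ in place of $r$. By Lemma \ref{l:rules}(c), its hypotheses hold for some $\mu=L^C$. Apart from the new cells and an error $O(\eta^2)$, the stress that remains is $\sum_{j\text{ odd}}\varphi_j\varpi r$. It is supported in $\{\tilde\chi=1\}$.

For the new velocity we have $\tD\Phi^j=O(\eta)$. We can therefore repeat the argument, with a larger $\mu$, for the cells $(\tilde\chi^{[0]}\tilde\varphi_j,\Phi^j)$, $j$ odd, now with $Y=\varphi_j\varpi r$ and no further stress. This second perturbation is supported in $\{\tilde\chi>0\}$, so it vanishes near the cells produced by the first.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:pot}]
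We sum over repeated indices.

(i) The symbol $X-\T(Xk)-(\hat k\cdot Xk)\Id$ annihilates $k$, so we may assume that $Xk=0$. With $B=\nu^{-2}\partial_\theta^{-2}X$, put
\[
\mathcal E^{iljh}=B^{ij}\hat k^l\hat k^h+B^{lh}\hat k^i\hat k^j-B^{ih}\hat k^l\hat k^j-B^{lj}\hat k^i\hat k^h .
\]
This tensor is antisymmetric in $(i,l)$ and in $(j,h)$, and it is symmetric under exchange of the two pairs. As in \cite{DS09}, the field $\partial_l\partial_h\big(\mathcal E^{iljh}(\psi)\big)$ is therefore symmetric and divergence--free. The term of its symbol in which both derivatives fall on $\theta$ equals $X^{ij}$. The other terms lie in $[A\lambda/\nu]$.

(ii) Let $\Theta^{ijl}$ be any field which is antisymmetric in $(i,j)$. Put $\Psi^{ij}=\partial_l\Theta^{ijl}$ and $w^i=\partial_j\Psi^{ij}$, so that $\dv w=0$. Using $\dv v=0$, one computes
\[
Dw^i+w\cdot\nabla v^i=\partial_j\big(D\Psi^{ij}+\partial_hv^i\,\Psi^{hj}+\partial_hv^j\,\Psi^{hi}\big)
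\]
and $D\Psi^{ij}=\partial_l\Xi^{ijl}$, where $\Xi^{ijl}=D\Theta^{ijl}-\partial_hv^l\,\Theta^{ijh}$. Since $\Xi$ is antisymmetric in its first two indices, \eqref{lin} holds with the symmetric field
\[
Z^{ij}=\partial_l(\Xi^{ilj}+\Xi^{jli})+\partial_hv^i\,\Psi^{hj}+\partial_hv^j\,\Psi^{hi}.
\]
We take for $\Theta^{ijl}$ the evaluation of $\nu^{-2}\partial_\theta^{-2}(b^i\hat k^j-b^j\hat k^i)\hat k^l$. Then $w$ and $\Psi$ are as claimed, and $Z$ has a symbol in $[AS/\nu]$. The identity \eqref{lin} remains true if a constant is added to $\psi$, so it holds for the symbols:
\[
\nu\,\partial_\theta(Zk)+\dv_xZ=(D^\psi+\nabla v)(b+b').
\]
Hence $Zk-\nu^{-1}\partial_\theta^{-1}(D^\psi b+\nabla v\,b)\in[AS\lambda/\nu^2]$, and we conclude by applying (i) to $Z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:taylor}]
Put $f=\sum_{j=0}^J(t_0-t)^jD^jf^0/j!$ with $J=14m+6$. Then $Df=(t_0-t)^JD^{J+1}f^0/J!$. Up to constants depending on $J$, its amplitude is $AT(T\mu)^{J-1}$. In $\nabla f-\nabla f^0$, the term $j=1$ has amplitude $AT$, and the terms $j\ge2$ have amplitude $A\lambda T^2(T\mu)^{j-2}$.
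\end{proof}

\section{Proof of the main results}\label{s:main}

Theorems \ref{t:main} and \ref{t:energy} are contained in the following more precise statement.

\begin{theorem}\label{t:precise}
Let $n\ge3$ and let $(v^0,p^0,R^0)$ be a subsolution supported in an open set $\Omega$. Then $v^0$ is a limit, in the sense of distributions, of velocities of weak solutions which have compact support in $\Omega$, satisfy \eqref{modulus}, and have a bounded energy defect and a $C^1$ energy.
\end{theorem}

Indeed, let $u\in C_c^\infty(\Omega)$ be divergence--free and nonzero. Then
\begin{equation}\label{start}
v^0=\Delta u,\qquad p^0=0,\qquad R^0=-\partial_t(\nabla u+\nabla u^T)-v^0\otimes v^0
\end{equation}
is a subsolution with $v^0\not\equiv0$.

\subsection{The waves}

\begin{lemma}\label{l:profile}
There are zero-mean functions $V$ and $U=V'$ on $\R/\mathbb Z$ such that
\[
\langle U^2\rangle=1,\qquad|U'V|\le1+C/H .
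\]
There is also a function $u\ge0$ with $\langle u\rangle=1$ and $uU'=0$. All three have amplitude and frequency $H^C$.
\end{lemma}

\begin{proof}
Solve $V''=-\vartheta(H|V|)/V$ with $V(0)=1$ and $V'(0)=0$. The right side is a smooth odd function of $V$. The quantity $V'^2$ equals $2\log(1/|V|)$ where $|V|\ge1/H$, and lies between $2\log H$ and $2\log2H$ elsewhere. Hence $V$ is periodic, with period between $1/C$ and $C$, and it changes sign under translation by half a period.

The function $-VV''=\vartheta(H|V|)$ has values in $[0,1]$. It equals $1$ except on a set of measure $C/H$ per period. Its mean is the mean of $V'^2$, which is therefore at least $1-C/H$. Also $V''=0$ on an interval of length $H^{-2}$, and we let $u$ be supported there. Now rescale to period $1$ and normalize so that $\langle V'^2\rangle=1$. The bounds on derivatives follow from Lemma \ref{l:rules}(d), applied to the vector field of the equation in the phase plane.
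\end{proof}

\begin{lemma}\label{l:wave}
Let $\tilde v$ have material derivative $\tD$, with $\nabla\tilde v,\tD\tilde v=O(1)$. Let $(\tilde\zeta,\tP)$ be a cell, let $\alpha$ be supported in $\{\tilde\zeta=1\}$, and assume that
\[
\nabla\tP,\nabla\tD\tP=O(1),\qquad\alpha=O(M^{-1/2}),\qquad\tD\tP_n=O(M^{-1.9}).
\]
Let $M^{3/2}/H\le N\le M^{3/2}$ and $k=\nabla\tP_n$. Regard all quantities on the cell as symbols, evaluated at $\theta=N\tP_n$. Then there is a divergence--free field $w=\alpha U\tE e_1+O(M^{-2})$, which is supported in $\supp\alpha$ and is the divergence of an $O(M^{-2})$ symbol, with the following properties.
\begin{itemize}
\item[(a)] With an $O(M^{-1})$ change of pressure, $w$ turns $\alpha^2\tE e_1\otimes\tE e_1$ into
\[
-N^{-1}V\,\T(g)+O(M^{-2.4}),\qquad g=\tD(\alpha\tE e_1)+\alpha\nabla\tilde v\,\tE e_1 .
\]
\item[(b)] Let $v'=\tilde v+w$, $D'=\tD+w\cdot\nabla$ and $s'=N\alpha U'$. Then
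\begin{gather*}
\nabla v'=s'\tE e_1\otimes k+O(1),\qquad\nabla D'\tP=s'e_1\otimes k+O(1),\\
D'v'=O(1),\qquad D'\tP_n=O(M^{-1.9}),\qquad D'^2\tP=\tD^2\tP+O(M^{-1/2}).
\end{gather*}
\item[(c)] The evaluation of a symbol in $\G(A;L^C,L^C,K^C)$ belongs to the class $\G(A;K^CN,L^C)$ defined with $D'$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:pot}(ii) with $\psi=N\tP_n$ and $b=\alpha U\tE e_1$, which is orthogonal to $k$. Here $\tD\psi=O(M^{-0.4})$, and $\lambda,S\le L^C$. We have
\[
\tD^\psi b+\nabla\tilde v\,b=Ug+N(\tD\tP_n)\partial_\theta b ,
\]
so $Z\equiv N^{-1}V\T(g)+O(M^{-2.4})$. Moreover
\[
w\otimes w-\alpha^2\tE e_1\otimes\tE e_1=(U^2-1)\alpha^2\tE e_1\otimes\tE e_1+O(M^{-2.5}).
\]
The first term on the right has zero mean and annihilates $k$. By Lemma \ref{l:pot}(i) it is equivalent to $O(M^{-2.5})$. This proves (a).

On symbols, $N^{-1}\partial_j$ acts as $N^{-1}\partial_j+k_j\partial_\theta$, and $D'$ acts as
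\[
\tD+w\cdot\nabla_x+N(\tD\tP_n+w\cdot k)\,\partial_\theta .
\]
Since $w\cdot k=O(M^{-2})$, the coefficients of the latter operator are $O(1)$. Hence $D'$ preserves the classes $O(A)$ of symbols, and (c) follows from Lemma \ref{l:rules}(c),(d). Part (b) follows from the identities
\[
D'\tP=\tD\tP+\nabla\tP\,w,\qquad D'^2\tP=\tD^2\tP+w\cdot\nabla\tD\tP+D'(\nabla\tP\,w)
\]
and $D'v'=\tD\tilde v+w\cdot\nabla\tilde v+D'w$.
\end{proof}

\subsection{Proof of Proposition \ref{p:step}}
Note that $M\le M'\le HM$, so $N$ is in the range allowed by Lemma \ref{l:wave}.

\medskip\noindent\textbf{Step 1. Separation.}
In each cell we decompose $Y$ by \eqref{decomp}, with
\[
\varrho=\frac2{d_0H^2M}\Big(s^2+\frac1{H^4K^2}\Big)^{-1/2}.
\]
By (A3) we have $|Y|\le d_0\varrho$. For $1\le i\le n_*$ we get $\gamma_i^2\le CK/M$ and $\gamma_i^2|s|\le C/(H^2M)$. By Lemma \ref{l:rules}(b),(c), all the data have time frequency at most $L^CM^{-0.9}$. In particular $D\gamma_i=O(M^{-1.4})$.

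Apply Proposition \ref{p:sep} with $\mu=L^{-3}$, $\eta=M^{-1}$, $\delta=M^{-0.9}$ and the cutoff $\chi^{[0]}$. We call the resulting cells \emph{of the first kind}. The stress $\varpi r+r_*$ which remains is $O(M^{-1.3})$. We remove it by Corollary \ref{c:generic}, with the cutoff $\tilde\chi$ and $\eta=M^{-1.3}$. This produces the cells \emph{of the second kind}, and it changes nothing near those of the first kind. We now have a velocity $\tilde v=v+O(M^{-1})$, with stress
\[
\sum_{\text{new cells}}\alpha^2\tE e_1\otimes\tE e_1+O(M^{-2.6}).
\]
In a cell of the first kind with index $i$, write $a=a_i$. Proposition \ref{p:sep}(c) gives
\begin{equation}\label{alpha}
\alpha^2|s|\,|a\cdot e_n|\le\frac{F+C/H}M,\qquad\alpha^2\le\frac{CHK}M,\qquad|\tD\alpha|\le\frac{K^C}{LM^{1/2}} .
\end{equation}
If $i\ne\pm$, the first of these quantities is at most $C/(HM)$.

\medskip\noindent\textbf{Step 2. The new stress.}
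We add the wave of Lemma \ref{l:wave} in each new cell, and call the resulting velocity $v'$. Let us compute $g$. In a cell of the first kind, \eqref{gradv} and Proposition \ref{p:sep}(b) show that, up to errors $O(M^{-0.9})$,
\[
\nabla\tilde v=s\,Ee_1\otimes\nabla\Phi_n,\qquad\tD\tE=0,\qquad\tE e_1=Ea,\qquad Ee_1=\tE B .
\]
Here $B=Qe_1$ is a unit vector orthogonal to $e_n$. With \eqref{alpha} it follows that
\begin{equation}\label{force}
g=\xi\,\tE B+g_1,\qquad\xi=\alpha s\,(a\cdot e_n),\qquad|g_1|\le\frac{K^C}{LM^{1/2}} .
\end{equation}
In a cell of the second kind, $\alpha$ and $g$ are $O(M^{-0.65})$, so \eqref{force} holds with $\xi=0$ and $B=e_1$. In both cases the new stress in the cell is
\[
\sigma\,\T(\tE B)+Y_1+O(M^{-2.4}),\qquad\sigma=-N^{-1}V\xi,\qquad Y_1=-N^{-1}V\,\T(g_1).
\]
By \eqref{alpha} we have $\xi^2\le CK/M$, and
\begin{equation}\label{sizes}
|s'|\le H^CK^{1/2}M,\qquad|\sigma|\le\frac{H^CK^{1/2}}{M^2},\qquad|Y_1|\le\frac{K^C}{LM^2}.
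\end{equation}
Lemma \ref{l:profile} gives the key estimate
\begin{equation}\label{key}
|\sigma s'|=|U'V|\,|\alpha\xi|\le\frac{F+C/H}M .
\end{equation}

\medskip\noindent\textbf{Step 3. Restoring the form of the stress.}
Put $\eps=H^{-3}$, $\tilde\eps=\eps\sqrt{1-\eps^2}$ and $\sigma_0=\eps/(KM^2)$, and define
\[
a'_\pm=\sqrt{1-\eps^2}\,B\pm\eps e_n,\qquad\gamma'_\pm=\Big(\frac{|\sigma|}{\tilde\eps}\Big)^{1/2}\vartheta\Big(\pm\frac\sigma{\sigma_0}\Big),\qquad\zeta'_\pm=\vartheta\Big(\pm\frac{2\sigma}{\sigma_0}\Big).
\]
Then $\tilde\eps(\gamma_+'^2-\gamma_-'^2)=\sigma-\sigma_1$, with $|\sigma_1|\le\sigma_0$. Put $\gamma^2=\gamma_+'^2+\gamma_-'^2$ and
\begin{gather*}
W_0=(1-\eps^2)\,\tE B\otimes\tE B,\qquad W_1=\tE B\otimes\tE e_n+\tE e_n\otimes\tE B,\\
W_2=\tE e_n\otimes\tE e_n .
\end{gather*}
Thus $\sum_\pm\gamma_\pm'^2\tE a'_\pm\otimes\tE a'_\pm=\gamma^2W_0+(\sigma-\sigma_1)W_1+\eps^2\gamma^2W_2$. We define
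\[
Y'=Y_1+\sigma_1W_1-\eps^2\gamma^2W_2-\langle\gamma^2\rangle\,u\,W_0 .
\]
The last term compensates the mean of $\gamma^2W_0$, and it does so where the shear $s'$ vanishes. Indeed,
\begin{multline*}
Y'+\sum_\pm\gamma_\pm'^2\tE a'_\pm\otimes\tE a'_\pm-\big(\sigma\T(\tE B)+Y_1\big)\\
=\sigma\big(W_1-\T(\tE B)\big)+\big(\gamma^2-\langle\gamma^2\rangle u\big)W_0 .
\end{multline*}
The right side is $O(M^{-2})$, has zero mean and annihilates $k$. By Lemma \ref{l:pot}(i) it is equivalent to $O(M^{-3.5})$. We thus obtain a subsolution $(v',p',R')$ whose stress has the form required in Definition \ref{d:adm}, with the cells $(\tilde\zeta,\tP)$ and with $r'=O(M^{-2.4})$.

\medskip\noindent\textbf{Step 4. Proof of (i) and (ii).}
The rescaling has $c=M/N$, so $c^2=M'/M^2$. Before rescaling, (A3) therefore follows from the bounds
\begin{gather*}
|s'|\le KM,\qquad\gamma_\pm'^2,|Y'|\le\frac K{M^2},\\
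\eps\gamma_\pm'^2|s'|\le\frac{F+C/H}M,\qquad|Y'|\,|s'|\le\frac1{4H^2M}.
\end{gather*}
The first line follows from \eqref{sizes}, since $H^CK^{1/2}\le K$. The next bound follows from \eqref{key}. For the last one we use $us'=0$, which gives
\[
|Y'|\,|s'|\le\frac{K^C}{LM}+C\sigma_0KM+C\eps^2\gamma^2|s'|\le\frac{C}{H^3M}.
\]

Let $\G'(A)=\G(A;LN,M^{0.1}/H)$, defined with $D'$. For the estimates in (A1) and (A2) it suffices that, before rescaling,
\begin{gather*}
\chi^{[1]},\tilde\zeta,\zeta'_\pm,\nabla\tP\in\G'(L),\qquad\nabla v',s'\in\G'(LM),\qquad D'v'\in\G'(M^{1/2}),\\
\gamma'_\pm\in\G'(L/M),\qquad Y'\in\G'(L/M^2),\qquad r'\in\G'(M^{-2.3}/H),\\
D'\tP_n\in\G'(M^{-1.4}/H),\qquad D'^2\tP\in\G'(M^{-0.4}/H),\\
\nabla D'\tP-s'e_1\otimes k\in\G'(M^{0.1}/H).
\end{gather*}
By Lemma \ref{l:wave}(c), we may check these bounds on symbols, with frequencies $(L^C,L^C,K^C)$. Outside the new cells $D'=\tD$, and we check them on functions. The bounds on $D'v'$ and $r'$, and those in the last two lines, hold with a power of $M$ to spare, by Step 3 and Lemma \ref{l:wave}(b).

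For the others, recall that $\alpha,\xi,g_1$, $\nabla\tP$, $\tE$, $\tilde\zeta$ and $\chi^{[1]}$ do not depend on $\theta$. By Lemma \ref{l:rules}(c), we may take their supremum bounds as amplitudes, with frequencies $L^C$. Hence the symbols $s'/M$, $M^2\sigma$ and $M^2Y_1$ have amplitude $K^C$. So does $\sigma/\sigma_0$, and by Lemma \ref{l:rules}(b) so do $\zeta'_\pm$, $M\gamma'_\pm$ and $M^2Y'$. Since $K^C\le L$, all the bounds follow.

The symbols $\gamma'_\pm,\zeta'_\pm,Y'$ are supported in $\supp\alpha$. The cutoffs $\zeta'_\pm$ have disjoint supports and equal $1$ on $\supp\gamma'_\pm$. In every new cell $\dist(\nabla\tP,\mathrm O_n)\le d+1/H$. The new cells, the perturbations and $r'$ all lie in $\supp\chi^{[0]}$, where $\chi^{[1]}=1$. This proves (i). As symbols, $y$ and $\Psi$ are $O(M^{-1/2})$ and $\pi$ is $O(M^{-1})$. Together with Lemma \ref{l:wave}(c), this gives (ii).

\medskip\noindent\textbf{Step 5. Proof of (iii).}
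Let $\Pi'$ be the analogue of $\Pi$ for the new subsolution, before rescaling. By (i), the estimate \eqref{flux} holds for it with the same right sides. In a new cell,
\[
\Pi'=(\sigma-\sigma_1)s'\,\tE e_1\cdot\tE B+\eps^2\gamma^2s'\,\tE e_1\cdot\tE e_n ,
\]
which differs from $\sigma s'\,\tE e_1\cdot\tE B$ by at most $C\eps/M$. Since $\langle U'V\rangle=-1$, we have $\langle\sigma s'\rangle=\alpha\xi$. Apply \eqref{ibp} once, with frequency $N$. It follows that, up to an error $C\mathcal V/(HM)$,
\[
\int\Pi'\,dx=\sum_{\text{first kind}}\int\alpha^2s\,(a\cdot e_n)\,Ee_1\cdot Ea\,dx .
\]
The cells with $i\ne\pm$ contribute at most $C\mathcal V/(HM)$. By Proposition \ref{p:sep}(d), those with $i=\pm$ contribute $\int\Pi\,dx$, up to $2\mathcal VM^{-3}$. Now (iii) follows from \eqref{flux}. \qed

\subsection{Proof of Theorem \ref{t:precise}}
Convolve $v^0$, $p^0$ and $v^0\otimes v^0+R^0$ with a narrow kernel of Gevrey class $2$. This allows us to assume that the subsolution is of Gevrey class $2$. Let $\chi$ be a cutoff of the same class, supported in $\Omega$ and equal to $1$ on the support of the subsolution.

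Put $H_q=(q+q_0)^2$, with $q_0$ so large that $H_q\ge H_0$ and $\sum_qC/H_q\le d_0$. Let $M_q=H_q^{\kappa\ell m}$. Choose first $c_0$ and then $\lambda_0$ large, and put $S_0=c_0\lambda_0$. By Lemma \ref{l:rules}(d), the subsolution rescaled by $(\lambda_0,S_0)$ is admissible, with parameters $(H_q,1,0)$ for $q=0$, with no cells and with $r=R$.

Proposition \ref{p:step} can now be applied indefinitely, since $F$ stays below $2$ and $d$ below $d_0$. In the original variables it gives subsolutions $(v_q,p_q,R_q)$, supported in $\supp\chi$, which are admissible after rescaling by $(\lambda_q,S_q)$. Here
\[
S_{q+1}=M_qS_q,\qquad\lambda_{q+1}=M_q^2M_{q+1}^{-1/2}\lambda_q .
\]
With $c_q=S_q/\lambda_q$, we find that
\begin{equation}\label{units}
c_q^3\lambda_q=c_q^2S_q=\mathcal FM_q
\end{equation}
for a number $\mathcal F$ independent of $q$. From one step to the next, $c_q$ decreases by a factor of at least $2$, while $\lambda_q$, $c_q\lambda_q$ and $c_q^2\lambda_q$ increase by a factor of at least $2$.

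Below, $C_*$ may depend on all these choices, but not on $q$ or $h$. We have $|R_q|\le c_q^2$, and by Proposition \ref{p:step}(ii),
\begin{align*}
|v_{q+1}-v_q|&\le c_q,&|\nabla_{x,t}(v_{q+1}-v_q)|&\le C_*M_q^2c_q\lambda_q,\\
|p_{q+1}-p_q|&\le c_q^2,&|\nabla_{x,t}(p_{q+1}-p_q)|&\le C_*M_q^2c_q^2\lambda_q .
\end{align*}
For the time derivatives we used that the $v_q$ are uniformly bounded. Hence $(v_q,p_q)$ converges uniformly to a weak solution $(v,p)$ supported in $\supp\chi$. Moreover, $v-v^0$ is the divergence of a field bounded by $\sum c_q/\lambda_q\le2c_0/\lambda_0$, and this can be made arbitrarily small.

Let $h=|X-X'|\le1/\lambda_0$, and let $\bar q$ be the largest index with $\lambda_{\bar q}h\le1$. We use the bounds on derivatives for $q\le\bar q$ and the uniform bounds for $q>\bar q$. By \eqref{units},
\[
|v(X)-v(X')|\le C_*\big(M_{\bar q}^2c_{\bar q}\lambda_{\bar q}h+c_{\bar q+1}\big)\le C_*M_{\bar q+1}^3h^{1/3}.
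\]
In the same way, $|p(X)-p(X')|\le C_*M_{\bar q+1}^3h^{2/3}$. Since $\bar q\le C_*\log\frac1h$, this proves \eqref{modulus} with $A=6\kappa\ell m$.

By \eqref{flux} and \eqref{units}, $|R_q:\nabla v_q|\le C\mathcal F$ for all $q$. Letting $q\to\infty$ in \eqref{balance}, we see that the energy defect is bounded. Finally, the energies $e_q$ of the $v_q$ satisfy $e_q'=\int R_q:\nabla v_q\,dx$. Proposition \ref{p:step}(iii) gives $|e'_{q+1}-e'_q|\le C_*/H_q$. This is summable, so $e\in C^1$. \qed

\section{The two-dimensional case}\label{s:plane}

In the plane we cannot choose a wave vector orthogonal to both $a$ and $e_1$. We therefore use only Corollary \ref{c:generic} and Lemma \ref{l:wave}, which hold for all $n\ge2$, and we keep the parameters fixed.

\begin{proof}[Proof of Theorem \ref{t:plane}]
Suppose that a subsolution and a cutoff $\chi$ satisfy
\begin{equation}\label{plane}
\nabla v,Dv,\chi\in\G(1;1,1),\qquad R\in\G(1/M;1,1),\qquad\chi=1\text{ on }\supp R .
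\end{equation}
Apply Corollary \ref{c:generic} with $r=R$, $\eta=1/M$ and the cutoff $\chi^{[0]}$. Then apply Lemma \ref{l:wave} in each new cell, with $N=M^{3/2}$. Since $g=O(M^{-1/2})$, the new subsolution satisfies, in the sense of symbols,
\[
R'=O(M^{-2}),\qquad\nabla v'=O(M),\qquad D'v'=O(1).
\]
The bounds of Proposition \ref{p:step}(ii) hold as before. Put $\lambda=L^{C_1}M^{3/2}$ and $c=L^{C_1}M^{-1/2}$, where $C_1$ is a large absolute constant. By Lemma \ref{l:wave}(c) and Lemma \ref{l:rules}(c), the new subsolution and the cutoff $\chi^{[1]}$ satisfy \eqref{plane} after rescaling by $(\lambda,c\lambda)$.

We start from a Gevrey mollification of \eqref{start} and iterate as in the proof of Theorem \ref{t:precise}, now with $\lambda_q=\lambda_0\lambda^q$ and $c_q=c_0c^q$. The limit is a weak solution with compact support in $\Omega$, and it is nonzero if $\lambda_0$ is large. Since $M$ is fixed, the bounds on the increments give $v\in C^{\beta_m}$ and $p\in C^{2\beta_m}$, where
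\[
\beta_m=\frac{\log(1/c)}{\log\lambda}=\frac{m-2C_1}{3m+2C_1}.
\]
It remains to choose $m$ so large that $\beta_m\ge\beta$.
\end{proof}

\end{document}
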